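\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,times}
\allowdisplaybreaks[4]
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\U}{\mathbf U}
\newcommand{\V}{\mathbf V}
\newcommand{\J}{\mathbf J}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bff}{\mathbf f}
\newcommand{\be}{\mathbf e}
\newcommand{\bx}{\mathbf x}
\newcommand{\bphi}{\boldsymbol\phi}
\newcommand{\B}{\mathscr B}
\newcommand{\cL}{\mathcal L}
\newcommand{\sL}{\mathsf L}
\newcommand{\sD}{\mathsf D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sub}[1]{\medskip\noindent{\bf #1}\ }

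\begin{document}

\title{\LARGE\bf Instability of the symmetric steady flows of a viscous liquid around a rotating torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A circular torus spins about its axis in a Navier--Stokes liquid that is at rest at infinity and subject to no body force. We prove that, if the torus is slender and the angular velocity lies in a suitable range, then \emph{every} steady Leray solution with the symmetries of the body is unstable, both spectrally and nonlinearly. The number of unstable eigenvalues grows at least linearly with the aspect ratio. We make no spectral hypothesis, and we assume neither uniqueness of the steady flow nor a rate of decay at infinity. The proof rests on an a priori description of these large steady flows, which is of interest in itself.
\end{abstract}

\noindent{\it AMS math.~classification (2020):} 35Q30, 35B35, 76D05, 76E05, 76U05.

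\section{Introduction}

{\bf 1.1. The initial--boundary value problem.}\ Let $(z,r,\theta)$ be cylindrical coordinates about the $x_1$--axis, with $z=x_1$. The obstacle is the solid torus
\[
\B=\{\rho\le1\},\qquad \rho:=\sqrt{(r-R)^2+z^2},\qquad R\ge10 .
\]
It rotates about the axis with angular velocity $\omega>0$. The units are chosen so that the radius of the tube and the kinematic viscosity equal $1$. The region $\Omega=\R^3\smallsetminus\B$ does not move, so we may work in an inertial frame:
\begin{equation}\label{NS}
\begin{gathered}
\partial_t\bu+\bu\cdot\nabla\bu=-\nabla p+\Delta\bu,\qquad \div\bu=0\qquad\text{in }\Omega,\\
\bu=\omega\be_1\times\bx\quad\text{on }\partial\Omega,\qquad \bu\to\mathbf0\quad\text{as }|\bx|\to\infty .
\end{gathered}
\end{equation}

\sub{1.2. Steady solutions and the perturbation equation.}
The problem is invariant under rotations about the axis and under the reflection $z\mapsto-z$. We call a field \emph{symmetric} if it is invariant under both. By a \emph{symmetric Leray solution} we mean a smooth, symmetric, steady solution $\U$ of \eqref{NS} such that
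\begin{equation}\label{class}
\nabla\U\in L^2(\Omega),\qquad 2\int_\Omega|\D\U|^2\dd\bx\le\omega T,\qquad
\Gamma:=rU_\theta\to0\quad\text{as }|\bx|\to\infty .
\end{equation}
Here $\D\U$ is the symmetric part of $\nabla\U$, and $T$ is the axial torque exerted by the body on the liquid. The second condition is the usual energy inequality. Leray's method of invading domains \cite{Le}, applied to symmetric fields, always leads to solutions in this class; see subsection 2.3. For large $\omega$ they are not known to be unique. As for any solution with finite Dirichlet integral, $\U\in L^6(\Omega)$, and $\U$, $\nabla\U$ are bounded and tend to zero at infinity \cite[Section X.5]{Ga1}.

Let $P_\sigma$ be the Helmholtz projection. A perturbation $\bv=\bu-\U$ satisfies
\begin{equation}\label{pert}
\frac{\mathrm d\bv}{\mathrm dt}=\cL\bv-P_\sigma(\bv\cdot\nabla\bv),\qquad
\cL\bv:=P_\sigma(\Delta\bv-\U\cdot\nabla\bv-\bv\cdot\nabla\U).
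\end{equation}
The operator $\cL$ acts in $L^2_\sigma(\Omega)$ on the domain of the Stokes operator, of which it is a relatively compact perturbation. Thus $\cL$ generates an analytic semigroup, and its spectrum in $\{\Re\lambda>0\}$ consists of isolated eigenvalues of finite multiplicity. Passing to the frame attached to the body shifts these eigenvalues by integer multiples of $\ii\omega$.

\sub{1.3. On steady-state stability.}
When the rotation is slow, there is a steady flow decaying like $|\bx|^{-1}$, and it is stable; see \cite{Ga2,GaSi,HiSh,LMZ}. For large flows the available results are conditional. Sazonov \cite{Sa} and Friedlander, Pavlovi\'c and Shvydkoy \cite{FPS} derived nonlinear instability from the presence of spectrum in the right half-plane. Galdi and Neustupa \cite{GaNe} extended this principle to rotating bodies of arbitrary shape, and showed that the unstable spectrum consists of eigenvalues. These works leave open whether an unstable eigenvalue actually occurs for the unforced flow around a concrete obstacle.

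\sub{1.4. Brief overview of known examples of instability.}
The classical rigorous examples start from an explicit flow, such as Couette flow between rotating cylinders \cite{Ve} or Kolmogorov flow \cite{MeSi}. On periodic domains even chaotic motions have recently been constructed \cite{Ch}. The viscous (Tollmien--Schlichting) instability of prescribed shear flows was proved by Grenier, Guo and Nguyen \cite{GGN}; see \cite{DrRe} for the classical asymptotics and \cite{LWZ} for recent progress. Gittler \cite{Gi} found such an instability numerically for axial flow between concentric cylinders. Albritton, Bru\'e and Colombo \cite{ABC} bent an unstable plane vortex into a ring of large radius, and sustained it by a body force.

In \eqref{NS} there is no force with which to prescribe the basic flow. That flow is known only through a compactness argument, and we need it at a large Reynolds number.

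\sub{1.5. Main results of this paper.}
We show that there is an absolute constant $\sigma_0$ with the following property. For each $\sigma_1>\sigma_0$ and all sufficiently large $R$, if
\begin{equation}\label{range}
\sigma_0\ \le\ \sigma:=\frac{\omega R}{\log R}\ \le\ \sigma_1,
\end{equation}
then every symmetric Leray solution has at least $cR$ unstable eigenvalues and is nonlinearly unstable in $L^2$. This is Theorem \ref{T2}. In particular, a steady flow that is stable at these speeds cannot be a symmetric Leray solution. We know of no earlier proof of instability for the unforced flow around a bounded obstacle of elementary shape.

The main difficulty is that the centrifugal force drives a meridional circulation. The energy inequality allows this circulation to be as strong as the shear near the body. In Theorem \ref{T1} we show that it is in fact smaller by a power of $R$, and that near the tube the flow has a logarithmic profile. The reason is that the level curves of $\Gamma$ are almost streamlines and cross the equatorial plane, where the stream function vanishes. The use of a line of symmetry goes back to Amick \cite{Am}, and level curves are central in the work of Korobkov, Pileckas and Russo \cite{KPR}, where they are those of the total head. We then prove that the logarithmic profile carries a Tollmien--Schlichting wave. Since the tube closes on itself, this wave gives rise to eigenvalues of $\cL$.

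We do not compute $\sigma_0$ or the threshold for $R$. We make no claim about steady flows that break the symmetries, or about angular velocities outside the range \eqref{range}.

\section{The structure of the steady flows}

{\bf 2.1. Notation.}\ We write $\U=\V+r^{-1}\Gamma\be_\theta$, where $\V$ is the meridional velocity, and we extend $\U$ into $\B$ by the rigid motion. Axisymmetric functions are identified with functions on the meridian half-plane $\{r>0\}$, on which $\mathrm dA=\mathrm dr\dd z$ and $\Delta_2=\partial_r^2+\partial_z^2$. We put
\[
S:=\omega R,\qquad \Gamma_\pm:=\omega(R\pm1)^2,
\]
and assume $S\ge1$. The letters $C$ and $c$ stand for positive constants that may change from line to line.

\sub{2.2. The balance of angular momentum.}
The azimuthal component of \eqref{NS} reads
\begin{equation}\label{swirl}
\V\cdot\nabla\Gamma=\Delta_2\Gamma-r^{-1}\partial_r\Gamma .
\end{equation}
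Equivalently, $\div\J=0$ for $\J:=\Gamma\V-r^2\nabla(\Gamma/r^2)$. The flux of $\J$ away from the body is $T$. Hence
\begin{equation}\label{flux}
\varphi_0T=-\int_\Omega\J\cdot\nabla\varphi\dd\bx
\end{equation}
for every Lipschitz function $\varphi$ of bounded support that equals a constant $\varphi_0$ on $\B$. We shall also use
\begin{equation}\label{split}
2|\D\U|^2=2|\D\V|^2+r^2|\nabla(\Gamma/r^2)|^2,\qquad
\|\nabla\U\|_2^2\le2\|\D\U\|_2^2,\qquad \|\nabla\V\|_2^2=2\|\D\V\|_2^2 .
\end{equation}

\begin{lemma}\label{L1}
For a symmetric Leray solution, $0\le\Gamma\le\Gamma_+$, and the sets $\{\Gamma>\tau\}$, $0<\tau<\Gamma_-$, are connected. Moreover,
\begin{equation}\label{crude}
\|\nabla\U\|_2^2\le CRS^4,\qquad T\le CR^2S^3 .
\end{equation}
If $0<\tau_1<\tau_2\le\Gamma_-$ and $\mathcal S=\{\tau_1<\Gamma<\tau_2\}$, then
\begin{equation}\label{level}
\int_{\mathcal S}|\nabla\Gamma|^2\dd\bx=(\tau_2-\tau_1)T,\qquad
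\int_{\mathcal S}r^{-1}\Gamma\,\partial_r\Gamma\dd\bx=0 .
\end{equation}
\end{lemma}

\begin{proof}
The function $\Gamma$ vanishes on the axis and at infinity, and lies between $\Gamma_-$ and $\Gamma_+$ on $\B$. The maximum principle for \eqref{swirl} gives the bounds on $\Gamma$. It also shows that each component of $\{\Gamma>\tau\}$ meets $\B$, which gives connectedness.

In \eqref{flux} take $\varphi=\chi(\rho)$, with $\chi=1$ for $\rho\le1$ and $\chi=0$ for $\rho\ge2$. We have $|\J|\le C(RS|\V|+R|\nabla\U|)$ on the support of $\nabla\chi$, whose volume is $O(R)$. Poincar\'e's inequality for $\V$ yields $T\le CR^{3/2}S\|\nabla\U\|_2$. Together with $\|\nabla\U\|_2^2\le\omega T$, this proves \eqref{crude}.

Let $F(\tau)=\min\{(\tau-\tau_1)_+,\tau_2-\tau_1\}$ and $\widetilde F(\tau)=\int_0^\tau\tau'F'(\tau')\dd\tau'$. The function $\widetilde F(\Gamma)$ is constant on $\B$ and has compact support in $\{r>0\}$. Therefore $r^{-1}\partial_r\widetilde F(\Gamma)$ and $\V\cdot\nabla\widetilde F(\Gamma)$ have zero integral. The first of these facts is the second identity in \eqref{level}. The first identity then follows from \eqref{flux} with $\varphi=F(\Gamma)$.
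\end{proof}

\sub{2.3. Decay of the angular momentum, and existence.}
The next two lemmas are proved in subsections 4.1 and 4.2.

\begin{lemma}\label{L2}
For $0<b\le\frac12$, the set $\{\Gamma>bR\}$ is contained in $\{|\bx|/R+R/r\le CS^8b^{-4}\}$.
\end{lemma}

\begin{lemma}\label{L3}
There are absolute constants $\alpha\in(0,1)$ and $R_1$ with the following property. If $R\ge R_1$, $1\le S\le(\log R)^2$ and $b=R^{-\alpha}$, then every symmetric Leray solution satisfies
\[
\Gamma\le3bR\qquad\text{for }\rho\ge bR .
\]
\end{lemma}

Lemmas \ref{L1} and \ref{L2} hold, with the same proofs, for symmetric steady solutions in $\Omega\cap\{|\bx|<L\}$, $L>4R$, that vanish on the outer sphere. With $\max\{S,1\}$ in place of $S$, the bound \eqref{crude} holds for all angular velocities between $0$ and $\omega$. So these solutions exist by the Leray--Schauder theorem. As $L\to\infty$, a subsequence converges locally, with all derivatives, to a symmetric steady solution of \eqref{NS}. The limit satisfies the energy inequality by lower semicontinuity, and $\Gamma\to0$ at infinity by Lemma \ref{L2}. Hence symmetric Leray solutions exist.

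\sub{2.4. The flow near the body.}

\begin{theorem}\label{T1}
There are absolute constants $\beta,c_1>0$ such that the following holds. Let $0<\sigma_0<\sigma_1$, let $R$ be sufficiently large depending on $\sigma_0,\sigma_1$, and assume \eqref{range}. Then every symmetric Leray solution satisfies
\begin{equation}\label{far}
\int_\Omega|\nabla\V|^2\dd\bx+\int_{\rho>R/4}|\D\U|^2\dd\bx\ \le\ R^{1-\beta}.
\end{equation}
Moreover, there is a number $s\in[\sigma/2,c_1\sigma]$, depending on the solution, such that
\begin{equation}\label{near}
\bigl\|\nabla\bigl(R^{-1}\Gamma+s\log\rho\bigr)\bigr\|_{L^2(B\smallsetminus\B,\,\mathrm dA)}\ \le\ R^{-\beta}
\end{equation}
for every unit disc $B$ of the meridian plane whose centre lies in $\{\rho\le R/2\}$.
\end{theorem}

\begin{proof}
Let $b=R^{-\alpha}$ and $\mathcal S=\{3bR<\Gamma<\Gamma_-\}$. By Lemma \ref{L3}, $\mathcal S\subset\{\rho\le bR\}$. By \eqref{level},
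\[
\int_{\mathcal S}r^2|\nabla(\Gamma/r^2)|^2\dd\bx
\ \ge\ \frac1{R^2(1+b)^2}\int_{\mathcal S}\Bigl|\nabla\Gamma-\frac{2\Gamma}r\be_r\Bigr|^2\dd\bx
\ \ge\ \frac{(\Gamma_--3bR)\,T}{R^2(1+b)^2}\ \ge\ (1-Cb)\,\omega T .
\]
Thus the azimuthal shear in $\mathcal S$ accounts for almost all of the power $\omega T$. Subtract this inequality from the energy inequality and use \eqref{split} and \eqref{crude}. The left side of \eqref{far} is then at most $CbRS^4\le R^{1-\beta_0}$, where $\beta_0=\alpha/2$.

Put $\Theta=\Gamma/R$ and $\rho_1=R^{\beta_0/8}$. Let $D$ be a disc of radius at most $\rho_1$ and at least $\rho_1/8$, centred in $\{\rho\le R/2\}$. On $\{\rho<3R/4\}$ we have $\int|\nabla\V|^2\dd A\le CR^{-\beta_0}$, and $\V=\mathbf 0$ for $\rho\le1$. Poincar\'e's inequality along a chain of $O(\log R)$ discs gives
\[
\|\V\|_{L^2(D)}\le C\rho_1R^{-\beta_0/2}\log R .
\]
Equation \eqref{swirl} can be written with the planar divergence as
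\[
\Delta_2\Theta=\div_2\bigl(\Theta\V+r^{-1}\Theta\be_r\bigr)+r^{-1}\Theta V_r+r^{-2}\Theta,\qquad 0\le\Theta\le CS .
\]
Also, $\Theta=S\,r^2/R^2$ on $\B$.

First let $D=\{\rho<\rho_1\}$. Let $\Theta_h$ be harmonic in $D\smallsetminus\B$, equal to $S$ for $\rho=1$ and to $\Theta$ on $\partial D$. The energy estimate for $\Theta-\Theta_h$ gives
\begin{equation}\label{harm}
\|\nabla(\Theta-\Theta_h)\|_{L^2(D\smallsetminus\B)}\le CS\rho_1\bigl(R^{-\beta_0/2}\log R+R^{-1}\bigr)\le R^{-\beta_0/4}.
\end{equation}
Write the radial part of $\Theta_h$ as $S-s\log\rho$. Since $0\le\Theta_h\le CS$, we have $|s|\le CS/\log\rho_1\le c_1\sigma$. The Fourier series of $\Theta_h$ shows that the gradient of the nonradial part is at most $CS/\rho_1$ for $\rho\le\rho_1/2$.

Next let $D$ have radius $\rho_1/8$ and centre in $\{\rho_1/4\le\rho\le R/2\}$. Then \eqref{harm} holds for the harmonic extension $\Theta_h$ of $\Theta|_{\partial D}$. Near the centre of $D$, both $|\nabla\Theta_h|$ and $|s|/\rho$ are at most $CS/\rho_1$. The two cases give \eqref{near} with $\beta=\beta_0/10$.

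It remains to bound $s$ from below. Formula \eqref{flux} with $\varphi=\chi(\rho)$ now yields $T=4\pi^2R^2(s+o(1))$. On the other hand, $\Gamma$ drops from at least $\Gamma_-$ at $\rho=1$ to at most $3bR$ at $\rho=bR$. By \eqref{level} and the formula for the capacity of an annulus,
\[
(\Gamma_--3bR)\,T=\int_{\mathcal S}|\nabla\Gamma|^2\dd\bx\ \ge\ 4\pi^2R(1-b)\,\frac{(\Gamma_--3bR)^2}{\log R}.
\]
Hence $s\ge(1-o(1))\sigma$.
\end{proof}

\section{Instability of the symmetric Leray solutions}

\begin{theorem}\label{T2}
There is an absolute constant $\sigma_0>0$ such that, for every $\sigma_1>\sigma_0$, one can find $R_0,\gamma,c_2>0$ with the following property. If $R\ge R_0$ and $\omega$ satisfies \eqref{range}, then for every symmetric Leray solution $\U$:
\begin{itemize}
\item[{\rm(i)}] the operator $\cL$ has at least $c_2R$ linearly independent eigenfunctions whose eigenvalues satisfy $\Re\lambda\ge\gamma$;
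\item[{\rm(ii)}] there is $\varepsilon>0$ such that, for each $\delta>0$, equation \eqref{pert} has a real strong solution $\bv$ on some interval $[0,t^*]$ with $\|\bv(0)\|_{1,2}\le\delta$ and $\|\bv(t^*)\|_2\ge\varepsilon$.
\end{itemize}
\end{theorem}

The proof occupies subsections 3.1--3.5. The analysis of the Orr--Sommerfeld equation is deferred to Section 4.

\sub{3.1. The problem for a straight tube.}
Let $E=\{\rho>1\}\subset\R^2$ and $s,k>0$. Consider the flow $s\log\rho\,\be_3$ along the cylinder $E\times\R$. Its perturbations $\bu\,\ee^{\ii kx_3+\mu t}$, where $\bu=(\bv,w)$ takes values in $\mathbb C^2\times\mathbb C$, lead to
\begin{equation}\label{lim}
(\mu+\ii ks\log\rho)\bu-(\Delta_2-k^2)\bu+s\rho^{-1}v_\rho\be_3+(\nabla p,\ii kp)=\bff .
\end{equation}
Put $W=\{\bu\in H^1_0(E):\ \div\bv+\ii kw=0\}$, and let $H$ be the closure of $W$ in $L^2(E)$. A \emph{weak solution} is an element of $W$ that satisfies \eqref{lim} when tested with the elements of $W$ of bounded support. We call $\mu$ an eigenvalue of \eqref{lim} if there is a nonzero weak solution with $\bff=\mathbf0$.

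\begin{lemma}\label{L4}
The eigenvalues of \eqref{lim} are isolated in $\{\Re\mu>0\}$. If $\mu$ is such an eigenvalue, there is $\bff\in L^2(E)$ of bounded support for which \eqref{lim} has no weak solution.
\end{lemma}

\begin{proof}
First omit the term $s\rho^{-1}v_\rho\be_3$. For $\Re\mu>0$, the Lax--Milgram lemma in the space $\{\bu\in W:\ (\log\rho)^{1/2}\bu\in L^2\}$ gives a solution $G(\mu)\bff$. The operator $G(\mu):L^2\to W$ is holomorphic in $\mu$, and its norm in $L^2$ is at most $1/\Re\mu$.

Let $\chi_L(\rho)=\chi(\rho/L)$. For $\bu\in W$, the fields
\[
\bu_L=\bigl(\chi_L\bv,\ \chi_Lw+\ii k^{-1}\bv\cdot\nabla\chi_L\bigr)
\]
belong to $W$, have bounded support, and converge to $\bu$. In particular, the space used above is dense in $H$, and so is the range of $G(\mu)$. Now test the homogeneous equation with $\bu_L$ and take the real part. The error terms are $O(L^{-1}\log L)$, so $\bu=\mathbf0$. Hence $G(\mu)\bff$ is the only weak solution.

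Thus \eqref{lim} is equivalent to $(I+\mathcal K(\mu))\bu=G(\mu)\bff$ in $H$, where $\mathcal K(\mu)\bu=G(\mu)(s\rho^{-1}v_\rho\be_3)$. This operator is compact, and it is small for large $\Re\mu$. The first assertion follows from the analytic Fredholm theorem. If \eqref{lim} were solvable for all $\bff$ of bounded support, the closed range of $I+\mathcal K(\mu)$ would be dense. The operator would then be surjective, and hence injective.
\end{proof}

\begin{lemma}\label{L5}
There is $s_0>0$ such that, for every $s\ge s_0$, problem \eqref{lim} has an eigenvalue with positive real part for some $k>0$.
\end{lemma}

This lemma is proved in subsections 4.3--4.6. We take $\sigma_0:=2s_0$, so that the number $s$ of Theorem \ref{T1} lies in $[s_0,c_1\sigma_1]$.

\sub{3.2. Localization of the perturbations.}
Let $\mathbf H_m\subset L^2_\sigma(\Omega)$ consist of the fields whose cylindrical components are proportional to $\ee^{-\ii m\theta}$. These spaces reduce $\cL$ and are mutually orthogonal. We consider the equation
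\begin{equation}\label{res}
(\mu+\ii m\omega-\cL)\bu=P_\sigma\bff\qquad\text{in }\mathbf H_m .
\end{equation}
Let $m/R$ and $\Re\mu$ be bounded below by positive constants. We claim that there are $\rho_0$ and $C$ such that, for all large $R$,
\begin{equation}\label{gard}
\|\bu\|_{1,2}\le C\bigl(\|\bu\|_{L^2(\rho<\rho_0)}+\|\bff\|_2\bigr).
\end{equation}
The energy identity gives
\begin{equation}\label{en}
\Re\mu\,\|\bu\|_2^2+\|\nabla\bu\|_2^2\le\int_\Omega|\D\U|\,|\bu|^2\dd\bx+\|\bff\|_2\|\bu\|_2 .
\end{equation}

For $\rho\le R/2$ we have $|\D\U|\le|\nabla\V|+C|\nabla\Theta|+CS/R$. Cover this region by unit discs, and apply Theorem \ref{T1} and the planar embedding $H^1\subset L^4$ on each. This gives
\[
\int_{\rho\le R/2}|\D\U|\,|\bu|^2\dd\bx\le C\int_\Omega\rho^{-1}|\bu|^2\dd\bx+CR^{-\beta/2}\|\bu\|_{1,2}^2 .
\]

For the remaining region, note that $g=|\bu|$ is axisymmetric and that $\|\bu/r\|_2\le(m-1)^{-1}\|\nabla\bu\|_2$. Therefore
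\[
\int g^4r\dd A\le\int\sup_zg^2\dd r\int\sup_r(rg^2)\dd z
\le C\|\bu/r\|_2\|\bu\|_2\|\nabla\bu\|_2^2\le CR^{-1}\|\bu\|_{1,2}^4 .
\]
By \eqref{far},
\[
\int_{\rho>R/2}|\D\U|\,|\bu|^2\dd\bx\le R^{(1-\beta)/2}\|\bu\|_4^2\le CR^{-\beta/2}\|\bu\|_{1,2}^2 .
\]
Inserting both bounds in \eqref{en} and choosing $\rho_0$ large, we obtain \eqref{gard}.

\sub{3.3. Passage to the limit.}
Consider symmetric Leray solutions $\U_n$ satisfying \eqref{range}, with operators $\cL_n$, and integers $m_n$, such that
\begin{equation}\label{seq}
R_n\to\infty,\qquad s_n\to s,\qquad m_n/R_n\to k>0 .
\end{equation}
Let $\bu_n$ solve \eqref{res} with $\mu_n\to\mu$, $\Re\mu>0$. Suppose that $\bu_n$ and $\bff_n$ are bounded in the normalized norm $(2\pi R_n)^{-1/2}\|\cdot\|_2$. Remove the factor $\ee^{-\ii m_n\theta}$, and regard $\bv_n=(u_{n,z},u_{n,r})$ and $w_n=-u_{n,\theta}$ as functions of $(z,r-R_n)$. Do the same with $\bff_n$.

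By \eqref{gard}, a subsequence of $(\bv_n,w_n)$ converges to some $\bu\in W$, weakly in $H^1$ and strongly in $L^4$ on bounded subsets of $E$. We may assume that $\bff_n$ converges weakly on bounded sets to some $\bff\in L^2(E)$. Then $\bu$ is a weak solution of \eqref{lim}, as we now check.

Let $(\bv',w')\in W$ have bounded support. For large $n$, the field with meridional part $(R_n/r)\bv'\ee^{-\ii m_n\theta}$ and azimuthal component $-(kR_n/m_n)w'\ee^{-\ii m_n\theta}$ is solenoidal and vanishes on $\partial\Omega$. We use it to test \eqref{res}. By Theorem \ref{T1} and the boundary conditions, we have in $H^1$ on bounded subsets of $E$
\[
\V_n\to\mathbf0,\qquad U_{n,\theta}-S_n\to-s\log\rho,\qquad
m_n\bigl(\omega_n-U_{n,\theta}/r\bigr)\to ks\log\rho .
\]
The terms due to curvature have coefficients $O(S_n/R_n)$, and they vanish in the limit. What remains is the weak form of \eqref{lim}.

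\sub{3.4. Proof of (i).}
Fix $s\in[s_0,c_1\sigma_1]$, and take $k$ and an eigenvalue $\mu_0$ from Lemma \ref{L5}. By Lemma \ref{L4} there is a closed disc $\mathcal O\subset\{\Re\mu>0\}$, centred at $\mu_0$, that contains no other eigenvalue of \eqref{lim}. We claim that, along any sequence \eqref{seq}, the operator $\cL_n-\ii m_n\omega_n$ in $\mathbf H_{m_n}$ has an eigenvalue in $\mathcal O$ for all large $n$.

Its resolvent is bounded on $\partial\mathcal O$, uniformly for large $n$. Otherwise there would be solutions of \eqref{res} with $\mu_n\in\partial\mathcal O$, with $\bu_n$ of normalized norm $1$, and with $\bff_n\to\mathbf0$ in that norm. By \eqref{gard} their limit would be nonzero, and so \eqref{lim} would have an eigenvalue on $\partial\mathcal O$.

Suppose that, along a subsequence, $\mathcal O$ contains no eigenvalue. By the maximum modulus principle, the resolvents at $\mu_0$ are then uniformly bounded. Given $\bff\in L^2(E)$ of bounded support, solve \eqref{res} with $\mu=\mu_0$ and with the right side that has the same components as $\bff$. Subsection 3.3 produces a weak solution of \eqref{lim}. This contradicts Lemma \ref{L4}, and the claim follows.

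Since the sequence \eqref{seq} was arbitrary, there is $\eta\in(0,k)$ with the following property. If $R>1/\eta$, if the number given by Theorem \ref{T1} is within $\eta$ of $s$, and if $|m/R-k|<\eta$, then $\cL$ has an eigenfunction in $\mathbf H_m$ with eigenvalue in $\mathcal O+\ii m\omega$. There are at least $\eta R$ such integers $m$. Finitely many intervals $(s-\eta,s+\eta)$ cover $[s_0,c_1\sigma_1]$, which proves (i).

\sub{3.5. Proof of (ii).}
The theorem of \cite{GaNe} assumes $|\nabla\U|\le C/|\bx|$, which is not known for our solutions. Since the semigroup is analytic here, we can use the classical argument of Henry \cite[Chapter 5]{He} instead.

Let $\lambda$ be an eigenvalue of $\cL$ with the largest real part $a>0$. Let $X$ be the domain of $(I-P_\sigma\Delta)^{4/5}$. Then $X\subset H^1\cap L^\infty$, and
\[
\|P_\sigma(\bv\cdot\nabla\bv)\|_2\le C\|\bv\|_X^2,\qquad
\|\ee^{t\cL}\bff\|_X\le Ct^{-4/5}\ee^{3at/2}\|\bff\|_2 .
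\]
In particular, \eqref{pert} is locally well posed in $X$. Choose an eigenfunction $\bphi$ with $\|\bphi\|_X=1$, real if $\lambda$ is real. Then $\|\Re(\ee^{\lambda t}\bphi)\|_2\ge c\,\ee^{at}$.

Let $\bv(0)=\delta\Re\bphi$. As long as $\|\bv(t)\|_X\le2\delta\ee^{at}$, Duhamel's formula gives
\[
\|\bv(t)-\delta\Re(\ee^{\lambda t}\bphi)\|_X\le C(\delta\ee^{at})^2 .
\]
Fix $\varepsilon_1$ so small that $C\varepsilon_1\le\frac12\min\{1,c\}$, and let $\delta<\varepsilon_1$. The solution exists and obeys this bound up to the time $t^*$ at which $\delta\ee^{at^*}=\varepsilon_1$. At that time $\|\bv(t^*)\|_2\ge c\varepsilon_1/2$. This completes the proof of Theorem \ref{T2}. \hfill$\square$

\section{Appendix}

{\bf 4.1. Proof of Lemma \ref{L2}.}\ In this subsection and the next we divide lengths and $\Gamma$ by $R$, and keep the velocity unchanged. The viscosity becomes $\nu=1/R$. The section of $\B$ becomes the disc of radius $\nu$ centred at $(z,r)=(0,1)$, and $\rho$ is the distance from that point. By Lemma \ref{L1},
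\begin{equation}\label{sc}
\int|\nabla\U|^2r\dd A\le CS^4,\qquad \int_{\Gamma<b}|\nabla\Gamma|^2r\dd A\le CS^3b .
\end{equation}
Since $|\nabla\Gamma|\le Cr|\nabla\U|$, the function $g=\min\{\Gamma,b\}$ satisfies $\int(r+r^{-1})|\nabla g|^2\dd A\le CS^4$.

The set $\mathcal H=\{\Gamma>b\}$ is connected and contains the body. Suppose it contains a point with $|\bx|=L>2$. Then it meets each half-circle $|\bx|=\varrho$ with $2<\varrho<L$. Integrating along this half-circle from the axis, where $g=0$, we get
\[
b^2\le\int(r+r^{-1})|\nabla g|^2\dd l\int\frac{\mathrm dl}{r+r^{-1}}\le C\log\varrho\int(r+r^{-1})|\nabla g|^2\dd l .
\]
Integration in $\varrho$ gives $(L-2)/\log L\le CS^4b^{-2}$.

Suppose next that $\mathcal H$ contains a point with $r=r_0<\frac12$. Then it meets each line $r=\mathrm{const}$ with $r_0<r<\frac12$. On such a line,
\[
b^2\le2\int|\Gamma\,\partial_z\Gamma|\dd z\le Cr^3\int|\nabla\U|^2\dd z .
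\]
Dividing by $r^2$ and integrating in $r$, we find $r_0^{-1}\le CS^4b^{-2}$. The lemma follows. \hfill$\square$

\sub{4.2. Proof of Lemma \ref{L3}.}
Put
\[
b=\nu^\alpha,\qquad h=b^K,\qquad \ell=h^5 .
\]
We shall choose first $K$ large and then $\alpha$ small. We write $X\preceq Y$ if $X\le b^{-C}Y$ for large $R$, with a constant $C$ that does not depend on $K$ or $\alpha$. Thus $S\preceq1$. All norms below refer to the measure $\mathrm dA$.

By Lemma \ref{L2}, there is a rectangle $\mathcal Q$, symmetric in $z$, on which $|\bx|+r^{-1}\preceq1$ and which contains a $b^C$--neighbourhood of $\mathcal H$. Define
\[
\psi(r,z)=-\int_0^zrV_r(r,z')\dd z',\qquad \zeta=r^{-1}(\partial_zV_r-\partial_rV_z).
\]
By the reflection symmetry, $V_z=0$ for $z=0$. Hence $\partial_r\psi=rV_z$, so $\psi$ is a stream function that vanishes on $\{z=0\}$. By \eqref{sc} and Sobolev's inequality,
\begin{equation}\label{H1}
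\|\U\|_{H^1(\mathcal Q)}+\|\Gamma\|_{H^1(\mathcal Q)}+\|\psi\|_{H^2(\mathcal Q)}\preceq1,
\qquad\text{and hence}\qquad \sup_{\rho\le\ell}|\psi|\preceq\ell^{1/2}.
\end{equation}
Outside the body we have
\begin{align}
\V\cdot\nabla\zeta-\nu(\Delta_2+3r^{-1}\partial_r)\zeta&=r^{-4}\partial_z(\Gamma^2),\label{vor}\\
\V\cdot\nabla\Gamma-\nu(\Delta_2-r^{-1}\partial_r)\Gamma&=0.\label{sw}
\end{align}

\smallskip\noindent{\it Step 1: $\Gamma$ is almost constant along streamlines.}
Let $\chi_1,\chi_2$ be cut-off functions supported in $\mathcal Q\smallsetminus\{\rho\le\ell/4\}$, with derivatives up to order two bounded by $\ell^{-C}$. We choose $\chi_2=1$ on $\mathcal H':=\mathcal H\smallsetminus\{\rho<\ell\}$, and $\chi_1=1$ on an $\ell^C$--neighbourhood of the support of $\chi_2$.

Multiply \eqref{vor} by $\chi_1^4\zeta$ and integrate by parts. By \eqref{H1} and Ladyzhenskaya's inequality,
\[
\nu\|\chi_1^2\nabla\zeta\|_2^2\le\ell^{-C}\bigl(1+\|\V\|_4\|\zeta\|_2\|\chi_1^2\zeta\|_4\bigr)
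\le\ell^{-C}\bigl(1+\|\chi_1^2\nabla\zeta\|_2^{1/2}\bigr).
\]
Thus $\|\chi_1^2\nabla\zeta\|_2\le\ell^{-C}\nu^{-2/3}$. By interior elliptic regularity for $\psi$ and interpolation, the $L^4$--norm of $\nabla\V$ on the support of $\chi_2$ is at most $\ell^{-C}\nu^{-1/3}$.

Now differentiate \eqref{sw} and multiply by $\chi_2^4\nabla\Gamma$. In the same way,
\[
\nu\|\chi_2^2\nabla^2\Gamma\|_2^2\le\ell^{-C}\bigl(1+\nu^{-1/3}\|\nabla\Gamma\|_2\|\chi_2^2\nabla\Gamma\|_4\bigr)
\le\ell^{-C}\nu^{-1/3}\bigl(1+\|\chi_2^2\nabla^2\Gamma\|_2^{1/2}\bigr).
\]
Thus $\|\chi_2^2\nabla^2\Gamma\|_2\le\ell^{-C}\nu^{-8/9}$. In view of \eqref{sw},
\begin{equation}\label{strong}
\|\V\cdot\nabla\Gamma\|_{L^2(\mathcal H')}+\nu\|\nabla\zeta\|_{L^2(\mathcal H')}\le\ell^{-C}\nu^{1/9}.
\end{equation}
Once $K$ is fixed, we take $\alpha$ so small that the right side is at most $\ell$ and that $\nu<\ell/4$.

\smallskip\noindent{\it Step 2: $\psi$ is small on most level curves of $\Gamma$.}
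Let $\tau\in(b,2b)$ be a regular value of $\Gamma$. The set $\{\Gamma=\tau\}$ is a finite union of Jordan curves. Each of them surrounds the body, since otherwise $\Gamma$ would be constant inside it. In particular, each of them meets the line $z=0$.

Starting from any point of such a curve, follow it until it reaches this line or the disc $\{\rho\le\ell\}$. We obtain
\[
m(\tau):=\sup_{\Gamma=\tau}|\psi|\ \le\ \sup_{\rho\le\ell}|\psi|+\int_{\{\Gamma=\tau\}\cap\mathcal H'}\frac{r\,|\V\cdot\nabla\Gamma|}{|\nabla\Gamma|}\dd l .
\]
The coarea formula, \eqref{H1} and \eqref{strong} give $\int_b^{2b}m\dd\tau\preceq\ell^{1/2}=h^{5/2}$.

\smallskip\noindent{\it Step 3: a layer in which $\V$ is small.}
The interval $(b,2b)$ contains at least $b/(6h)$ disjoint intervals of length $3h$. One of them, say $I$, satisfies
\begin{equation}\label{pig}
\int_Im\dd\tau\preceq h^{7/2},\qquad \int_{\Gamma\in I}\bigl(1+|\U|^2+|\nabla\U|^2\bigr)\dd A\preceq h .
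\end{equation}
Choose regular values $\tau_1$ in the first third and $\tau_2$ in the last third of $I$ with $m(\tau_1),m(\tau_2)\le m_0$, where $0<m_0\preceq h^{5/2}$. Put $\mathcal A=\{\tau_1<\Gamma<\tau_2\}$.

The function $\psi_1=(|\psi|-m_0)_+$ vanishes on $\partial\mathcal A$. By integration by parts and the Faber--Krahn inequality,
\[
\|\nabla\psi_1\|^2_{L^2(\mathcal A)}\le\|\psi_1\|_{L^2(\mathcal A)}\|\Delta_2\psi\|_{L^2(\mathcal A)}
\le C|\mathcal A|^{1/2}\|\nabla\psi_1\|_{L^2(\mathcal A)}\|\Delta_2\psi\|_{L^2(\mathcal A)} .
\]
So $\|\nabla\psi_1\|_{L^2(\mathcal A)}\preceq h$, by \eqref{pig}.

To treat the set where $|\psi|\le m_0$, multiply $\Delta_2\psi$ by the truncation of $\psi$ at the levels $\pm m_0$ and by a cut-off function that is supported in $\mathcal Q$ and equals $1$ on $\mathcal H$. This gives $\int_{\mathcal H\cap\{|\psi|\le m_0\}}|\nabla\psi|^2\dd A\preceq m_0$. Altogether,
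\begin{equation}\label{layer}
\|\V\|_{L^2(\mathcal A)}\preceq h,\qquad \|\zeta\|_{L^2(\mathcal A)}\preceq h^{1/2}.
\end{equation}

\smallskip\noindent{\it Step 4: the set $\{\Gamma>2b\}$ has small area.}
Take a smooth $F\ge0$, supported in the middle third of $I$, with $\int F=1$, $F\le C/h$ and $|F'|\le C/h^2$. Let $\chi_3$ vanish for $\rho\le\ell$, equal $1$ for $\rho\ge2\ell$, and satisfy $|\nabla\chi_3|\le C/\ell$. Multiply \eqref{vor} by $r\varphi$, where
\[
\varphi=z\,r^3\chi_3\,F(\Gamma),
\]
and integrate.

Put $\widetilde F(\tau)=\int_0^\tau2\tau'F(\tau')\dd\tau'$. Then $0\le\widetilde F\le4b$, and $\widetilde F(\tau)\ge2b$ for $\tau\ge2b$. Since $|z\nabla\chi_3|\le C$, the right side of \eqref{vor} contributes
\[
\int z\chi_3\,\partial_z\widetilde F(\Gamma)\dd A=-\int\widetilde F(\Gamma)\,\partial_z(z\chi_3)\dd A\ \le\ -2b\,|\{\Gamma>2b\}|+C\ell^2 .
\]
The convective term equals $-\int r\zeta\,\V\cdot\nabla\varphi\dd A$. By \eqref{strong} and \eqref{layer}, its absolute value is
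\[
\preceq\ h^{-1}\|\zeta\|_{L^2(\mathcal A)}\|\V\|_{L^2(\mathcal A)}
+h^{-2}\|\zeta\|_{L^2(\mathcal A)}\|\V\cdot\nabla\Gamma\|_{L^2(\mathcal H')}\ \preceq\ h^{1/2}.
\]
The viscous term is $\preceq\nu\|\nabla\zeta\|_{L^2(\mathcal H')}\|\varphi\|_{H^1}\preceq\ell h^{-2}$. Hence $|\{\Gamma>2b\}|\preceq h^{1/2}$.

\smallskip\noindent{\it Step 5: conclusion.}
Let $g=\min\{(\Gamma-2b)_+,b\}$. On each line parallel to a coordinate axis that meets $\{\Gamma>3b\}$, the total variation of $g$ is at least $2b$. Since this set is connected,
\[
b\,\operatorname{diam}\{\Gamma>3b\}\le\int|\nabla g|\dd A\le|\{\Gamma>2b\}|^{1/2}\|\nabla\Gamma\|_{L^2(\mathcal Q)}\preceq h^{1/4}=b^{K/4}.
\]
For a large absolute constant $K$, the diameter is less than $b$. The set contains the centre of the tube, and so the lemma follows. \hfill$\square$

\sub{4.3. Proof of Lemma \ref{L5}: the Orr--Sommerfeld equation.}
In the rest of the paper $c$ denotes the wave speed. We seek $\mu=-\ii ksc$ with $\Im c>0$, and a solution of the form
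\[
\bv=-\ii k\rho^{-1}\psi\,\be_\rho,\qquad w=\rho^{-1}\partial_\rho\psi,\qquad \psi=\psi(\rho).
\]
Put $y=\log\rho$, let a prime denote $\partial_y$, and set
\[
\sL\psi=(\ee^{-2y}\psi')'-k^2\psi,\qquad |\sD\psi|^2=\ee^{-2y}|\psi'|^2+k^2|\psi|^2,\qquad \epsilon^3=\frac1{ks}.
\]
Elimination of the pressure turns \eqref{lim}, with $\bff=\mathbf0$, into
\[
(y-c)\sL\psi+2\ee^{-2y}\psi=-\ii\epsilon^3\sL^2\psi\quad\text{for }y>0,\qquad \psi(0)=\psi'(0)=0 .
\]
In the spirit of \cite{GGN}, we split this equation into a Rayleigh part and an Airy part. Put $\psi=(y-c)\xi$ and $g=\sL\psi+2\ee^{-2y}\xi$. The problem becomes
\begin{gather}
P'-k^2(y-c)^2\xi=(y-c)g,\qquad P:=\ee^{-2y}(y-c)^2\xi',\label{Ray}\\
\mathsf Ag:=(y-c)g+\ii\epsilon^3\sL g=2\ii\epsilon^3\sL(\ee^{-2y}\xi),\label{Airy}
\end{gather}
with $\xi(0)=P(0)=0$.

We now relate $s$ to $k$. For small $k$, let $\Lambda=\log(1/k)$ and
\[
\mathcal E(k)=\min\Bigl\{\int_1^\infty y^2|\sD\xi|^2\dd y:\ \xi(1)=1\Bigr\}.
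\]
This is a continuous function of $k$. A test function that equals $1$ up to $y=\Lambda$ and vanishes beyond $\Lambda+1$ gives $\mathcal E\le Ck^2\Lambda^3$. Hence the minimizers tend to $1$ locally uniformly as $k\to0$, and so $\mathcal E/k^2\to\infty$.

Let $\kappa$ be a large constant, to be fixed in subsection 4.6, and set
\[
\epsilon=\mathcal E(k)/\kappa,\qquad c=\epsilon Z .
\]
Here $Z$ ranges over a closed disc $\mathcal Z\subset\{\Im Z>0\}$, also to be fixed there. Then $s=1/(k\epsilon^3)$ is continuous in $k$ and tends to infinity as $k\to0$. It therefore suffices to find an eigenvalue for every sufficiently small $k$. Below, constants may depend on $\kappa$ and $\mathcal Z$, and $o(1)$ refers to $k\to0$, uniformly in $Z$. Note that $k^2/\epsilon\to0$, that $\epsilon^{1/2}\Lambda^3\to0$, and that $|y-c|$ is comparable to $y+\epsilon$.

\sub{4.4. The Airy equation.}
Choose $M\ge1$ with $M\Im Z-\Re Z\ge1$ on $\mathcal Z$, and put $d=y+N\epsilon$, where $N=2\sqrt M$. If $g(0)=0$, integration by parts shows that $\mathcal I=\int_0^\infty d\,\bar g\,\mathsf Ag\dd y$ satisfies
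\begin{align*}
\Re\mathcal I-M\Im\mathcal I&\ge\int d\,(y+\epsilon)|g|^2+M\epsilon^3\int d\,|\sD g|^2-2M\epsilon^3\int|\sD g|\,|g|\\
&\ge\frac12\int d\,(y+\epsilon)|g|^2+\frac M2\epsilon^3\int d\,|\sD g|^2 .
\end{align*}
By the Lax--Milgram lemma, the problem $\mathsf Ag=f+\epsilon^3\sL\phi$, $g(0)=0$, has a unique solution for which the last expression is finite. Using $d\ge\epsilon$, we obtain
\begin{equation}\label{Aest}
\|d\,g\|_2\le C\bigl(\|f\|_2+\epsilon^{3/2}\|d^{1/2}\sD\phi\|_2\bigr),
\end{equation}
with norms taken in $L^2(0,\infty;\mathrm dy)$.

The function $\mathsf a(Y)=\Ai(\ee^{\ii\pi/6}(Y-Z))$ solves $\mathsf a''=\ii(Y-Z)\mathsf a$ and decays faster than exponentially as $Y\to\infty$. Put $g_0(y)=\epsilon^{-1}\mathsf a(y/\epsilon)$, and introduce the norm
\[
\|g\|_*=\|d\,g\|_{L^1(0,1)}+\|d\,g\|_{L^2(1,\infty)} .
\]
Since $\mathsf Ag_0=\ii\epsilon^3(\sL-\partial_y^2)g_0$, we have
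\begin{equation}\label{g0}
\|g_0\|_*\le C\epsilon,\qquad \|\mathsf Ag_0\|_2\le C\epsilon^{3/2}.
\end{equation}

\sub{4.5. The Rayleigh equation.}
For $y\ge1$ we have $(y-c)^2=y^2(1+O(\epsilon))$. So the form associated with \eqref{Ray} is coercive on $(1,\infty)$ in the norm $\|y\sD\xi\|_2$. Let $\xi_0$ be the solution of the homogeneous equation with $\xi_0(1)=1$ for which this norm is finite, and let $P_0$ be the corresponding $P$. Then
\[
\|y\sD\xi_0\|^2_{L^2(1,\infty)}\le2\mathcal E,\qquad \|\xi_0\|_{L^2(1,\infty)}\le C\Lambda^{3/2},\qquad P_0(1)=-\mathcal E\,(1+O(\epsilon)).
\]
The last relation follows by testing the equation with the minimizer that defines $\mathcal E$.

On $[0,1]$ we have
\[
P_0(y)=P_0(1)-k^2\int_y^1(y'-c)^2\xi_0\dd y',\qquad
\xi_0(y)=1-\int_y^1\frac{\ee^{2y'}P_0}{(y'-c)^2}\dd y' .
\]
Since $\int_0^1|y-c|^{-2}\dd y\le C/\epsilon$ and $k^2/\epsilon\to0$, it follows that $\xi_0$ is bounded on $[0,1]$ and that $P_0=-\mathcal E(1+o(1))$ there. Consequently,
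\begin{equation}\label{xi0}
\xi_0(y)=1+\frac{\kappa\epsilon}{y-c}+o(1)\qquad\text{uniformly on }[0,1].
\end{equation}
In particular, $\xi_0(0)=1-\kappa/Z+o(1)$ is bounded away from zero, because $\Im Z>0$.

Hence, if $\|g\|_*<\infty$, equation \eqref{Ray} has exactly one solution $\xi=\xi[g]$ with $\xi(0)=0$ and $y\sD\xi\in L^2(1,\infty)$. Green's identity gives
\begin{equation}\label{Green}
-P(0)\,\xi_0(0)=\int_0^\infty(y-c)\,g\,\xi_0\dd y .
\end{equation}
So $|P(0)|\le C\Lambda^{3/2}\|g\|_*$. Integrating \eqref{Ray} from $y=0$, and using $k^2/\epsilon\to0$ once more, we get on $[0,1]$
\[
|P|+d^2|\xi'|+\epsilon|\xi|\le C\Lambda^{3/2}\|g\|_* .
\]
On $(1,\infty)$, coercivity gives $\|y\sD\xi\|_2\le C(\mathcal E^{1/2}|\xi(1)|+k^{-1}\|g\|_*)$, and we have $k^{-1}\le C\Lambda^{3/2}\epsilon^{-1/2}$. Also $|\xi(y)|\le|\xi(1)|+\ee^y\|\sD\xi\|_{L^2(1,\infty)}$ for $y\ge1$. These bounds imply
\begin{equation}\label{Rest}
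\bigl\|d^{1/2}\sD\bigl(\ee^{-2y}\xi[g]\bigr)\bigr\|_2\le C\Lambda^{3/2}\epsilon^{-1}\|g\|_* .
\end{equation}

\sub{4.6. The dispersion relation.}
We solve \eqref{Ray}, \eqref{Airy} in the form $g=g_0+g_1$, $\xi=\xi[g]$, where
\[
\mathsf Ag_1=-\mathsf Ag_0+2\ii\epsilon^3\sL\bigl(\ee^{-2y}\xi[g_0+g_1]\bigr),\qquad g_1(0)=0 .
\]
By \eqref{Aest} and \eqref{Rest}, this is a linear fixed point problem for $g_1$ whose operator has norm $O(\epsilon^{1/2}\Lambda^{3/2})$ with respect to $\|\cdot\|_*$. For small $k$ it has a unique solution, which is holomorphic in $Z$. By \eqref{g0}, $\|g_1\|_*\le C\epsilon^{3/2}\Lambda^{3/2}$.

By \eqref{Green}, the remaining boundary condition $P(0)=0$ is equivalent to the vanishing of
\[
\mathcal D_k(Z):=\epsilon^{-1}\int_0^\infty(y-c)\,g\,\xi_0\dd y .
\]
The contribution of $g_1$ is $O(\epsilon^{1/2}\Lambda^3)$. In view of \eqref{xi0}, $\mathcal D_k$ converges uniformly on $\mathcal Z$ to
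\[
\mathcal D(Z)=\int_0^\infty(Y-Z+\kappa)\,\mathsf a(Y)\dd Y=\ii\,\mathsf a'(0)+\kappa\int_0^\infty\mathsf a(Y)\dd Y .
\]
This is the classical long-wave dispersion function; compare \cite{DrRe}.

Put $\eta=\ee^{-5\pi\ii/6}Z$. The standard expansions of the Airy function and of its integral \cite[Chapter 11]{Ol} give
\[
\Ai'(\eta)\Big/\int_\eta^\infty\Ai=-\eta\bigl(1+\eta^{-3/2}+O(\eta^{-3})\bigr)
\qquad\text{as }\eta\to\infty,\quad|\arg\eta|\le\tfrac{11}{12}\pi .
\]
Therefore, for $|Z-\kappa|\le1$ and large $\kappa$,
\[
\mathcal D(Z)\Big/\int_0^\infty\mathsf a\dd Y=\kappa-Z+\ee^{\ii\pi/4}Z^{-1/2}+O(\kappa^{-2}).
\]
Let $\mathcal Z$ be the closed disc with centre $\kappa+\ee^{\ii\pi/4}\kappa^{-1/2}$ and radius $\kappa^{-1}$. Fix $\kappa$ so large that $\mathcal Z\subset\{\Im Z>0\}$ and that Rouch\'e's theorem gives exactly one zero of $\mathcal D$ in the interior of $\mathcal Z$. By Hurwitz's theorem, $\mathcal D_k$ has a zero in $\mathcal Z$ for every sufficiently small $k$.

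At this zero, $\psi=(y-c)\xi$ solves the Orr--Sommerfeld equation with both boundary conditions. It is nontrivial, because $g(0)=\epsilon^{-1}\Ai(\eta)$ and all zeros of $\Ai$ are real. Since $\sD\psi$ and $\sL\psi=g-2\ee^{-2y}\xi$ belong to $L^2(\mathrm dy)$, the corresponding velocity and its curl belong to $L^2(E)$. So the velocity lies in $W$, and it is a nonzero weak solution of \eqref{lim} with $\bff=\mathbf0$ and
\[
\Re\mu=ks\epsilon\,\Im Z>0 .
\]
This proves Lemma \ref{L5}. \hfill$\square$

\end{document}
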